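\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\tor}{\mathsf t}
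\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}

\title{Stable commutator length and the torsion growth of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unconditional torsion growth formula for closed hyperbolic 3-manifolds that Benjamini--Schramm converge to $\HH^3$ with injectivity radius bounded below. Closed geodesics of length linear in the volume $V$, counted up to homologies of roughly linear genus, number $e^{V/6\pi+o(V)}$. The amount by which the torsion in homology falls short of this number is measured, up to a subexponential factor, by counting geodesics that are far apart in stable commutator length. This gives an isoperimetric condition that is necessary and sufficient for torsion to grow at the rate predicted by Bergeron--Venkatesh, L\^e and L\"uck. We also construct congruence towers whose stable isoperimetric constant decays polynomially in the volume.
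\end{abstract}

\section{Introduction}

Bergeron and Venkatesh \cite{BV}, L\^e \cite{Le} and L\"uck \cite{Luck} predicted that along suitable towers of covers $M_n$ of a hyperbolic 3-manifold,
\begin{equation}\label{eq:BV}
\lim_{n\to\infty}\frac{\log|H_1(M_n;\Z)_{\rm tors}|}{\vol(M_n)}=\frac1{6\pi}.
\end{equation}
Some hypothesis on the sequence is needed. Brock and Dunfield \cite{BD} found integer homology spheres that Benjamini--Schramm converge to $\HH^3$, and Guo \cite{Guo} found cofinal towers of link complements with no torsion at all. The central case is that of congruence covers of an arithmetic manifold, where one has the following conditional result.

\begin{thm}[\cite{BSV}]\label{thm:BSV}
Let $M_n$ be congruence covers of a closed arithmetic hyperbolic 3-manifold, with volumes $V_n\to\infty$. Then \eqref{eq:BV} holds provided that:
\begin{enumerate}
\item for each $\eta>0$ there is $c>0$ such that the eigenvalues of the 1-form Laplacian satisfy $\sum_{0<\lambda<c}|\log\lambda|\le\eta V_n$ for large $n$;
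\item $b_1(M_n)=o(V_n/\log V_n)$;
\item $H_2(M_n;\R)$ is spanned by surfaces of genus at most $V_n^{C}$.
\end{enumerate}
\end{thm}

Lipnowski and Stern \cite{LS} proposed to understand the first condition through the complexity of surfaces bounding loops. Their work and that of Rudd \cite{Rudd,RuddM} compare the first coexact eigenvalue with the stable isoperimetric constant
\[
\rho(M)=\inf_\gamma\frac{|\gamma|}{\scl(\gamma)},
\]
the infimum being over nontrivial rationally nullhomologous closed geodesics. These comparisons concern a single eigenvalue and lose a power of the volume, and for this reason they do not lead to \eqref{eq:BV}. Zung \cite{Zung} and Rudd \cite{RuddF} obtained lower bounds for $|H_1|$ directly from filling inequalities. As explained in \cite{RuddF}, Zung's bound cannot give exponential growth in a residual tower, because the isoperimetric constant tends to zero there.

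In this paper we count hard-to-fill geodesics instead of looking for the worst one. The count turns out to be exactly the missing term in \eqref{eq:BV}, so that the three conditions of Theorem \ref{thm:BSV} can be replaced by one condition which is also necessary. We do not prove \eqref{eq:BV} for congruence covers. What we prove for them unconditionally is the corresponding statement in which homologies are required to have genus $V^{1+o(1)}$.

\subsection{Results}

Throughout, $M$ is a closed oriented hyperbolic 3-manifold with volume $V$ and $\inj(M)\ge\e$. Let $M_{<R}$ be the set of points with injectivity radius less than $R$. We call $M$ \emph{$R$-almost thick} if
\[
\vol(M_{<R})\le V/R .
\]
This condition gets weaker as $R$ decreases. A sequence Benjamini--Schramm converges to $\HH^3$ exactly when, for each $R$, its terms are eventually $R$-almost thick. By \cite[Theorem 1.12]{ABB}, the congruence covers of large volume of a fixed closed arithmetic manifold are $(c\log V)$-almost thick for some $c>0$.

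Closed geodesics are oriented and need not be primitive, and we include the constant loop. Thus they correspond to conjugacy classes in $\pi_1M$. We measure the distance between two of them in two ways. Let $\delta_\Z(\gamma,\gamma')$ be the least genus of a compact connected oriented surface mapping to $M$ with boundary $\gamma\sqcup\gamma'^{-1}$. Let
\[
\delta_\R(\gamma,\gamma')=\scl(\gamma+\gamma'^{-1})=\inf_\Sigma\frac{\chi_-(\Sigma)}{2m},
\]
where $\partial\Sigma$ covers each of $\gamma$ and $\gamma'^{-1}$ positively with total degree $m$; see \cite[Section 2.6]{Cal}. In both cases the distance is $\infty$ if there is no such surface. For $\Lambda=\Z$ or $\R$, define
\[
N_\Lambda(L,G)=\text{the largest number of closed geodesics of length at most $L$ with pairwise }\delta_\Lambda>G .
\]
Finally, let $h(L)$ be the number of classes in $H_1(M;\Q)$ represented by closed geodesics of length at most $L$. Note that $1\le h(L)\le N_\R(L,G)$.

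The first theorem says that the predicted growth rate is always correct if one only allows homologies of controlled genus.

\begin{bigthm}\label{thm:A}
There is $K_0=K_0(\e)$ such that for every $K\ge K_0$ there are constants $C$ and $R_0$, depending on $\e$ and $K$, with the following property. If $M$ is $R$-almost thick with $R\ge R_0$, and $g\ge R^2$, then
\[
\Bigl|\log N_\Z(KV,gV)-\frac V{6\pi}\Bigr|\le CV\,\frac{\log g}{R}.
\]
\end{bigthm}

For a Benjamini--Schramm convergent sequence one may take $R=\sqrt g$, so the error is $o(V)$ if $n\to\infty$ and then $g\to\infty$. For congruence covers one may take $R=c\log V$. Hence for each $\eta>0$ there is $\delta>0$ such that every large congruence cover contains $e^{(1/6\pi-\eta)V}$ closed geodesics of length at most $KV$, no two of which cobound a surface of genus at most $V^{1+\delta}$.

The second theorem separates the actual torsion from the rest of the count.

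\begin{bigthm}\label{thm:B}
Under the hypotheses of Theorem \ref{thm:A},
\[
\Bigl|\log|H_1(M;\Z)_{\rm tors}|+\log h(KV)+\log N_\R(KV,gV)-\frac V{6\pi}\Bigr|\le CV\,\frac{\log g}{R}.
\]
\end{bigthm}

No assumption is made on eigenvalues, Betti numbers or Thurston norms, and the manifolds need not cover a common base. Since the last two logarithms are nonnegative, Theorem \ref{thm:B} contains L\^e's upper bound \cite{Le} for covers of a closed hyperbolic manifold. It also says when that bound is attained.

\begin{cor}\label{cor:1}
Let $M_n$ Benjamini--Schramm converge to $\HH^3$, with $\inj(M_n)\ge\e$ and volumes $V_n$, and fix $K\ge K_0$. Then \eqref{eq:BV} holds if and only if
\[
\lim_{g\to\infty}\ \limsup_{n\to\infty}\ \frac{\log N_\R(KV_n,gV_n)}{V_n}=0 .
\]
\end{cor}

In words, torsion grows at the predicted rate exactly when geodesics of linear length fall into subexponentially many clusters of linear diameter for stable commutator length. For rational homology spheres we get an estimate in terms of $\rho(M)$ with no loss depending on the volume. Write $\log_+x=\max\{0,\log x\}$.

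\begin{cor}\label{cor:2}
There are constants $C$ and $R_0$ depending only on $\e$ such that if $b_1(M)=0$ and $M$ is $R$-almost thick with $R\ge R_0$, then
\[
\Bigl|\frac{\log|H_1(M;\Z)|}{V}-\frac1{6\pi}\Bigr|\le C\,\frac{\log R+\log_+(1/\rho(M))}{R}.
\]
\end{cor}

Thus $\rho(M)\ge e^{-o(R)}$ is enough for \eqref{eq:BV}. Conversely, a homology sphere of large injectivity radius $R$ must contain a geodesic whose stable commutator length exceeds its length by a factor exponential in $R$. One might hope to verify $\rho(M)\ge e^{-o(R)}=V^{-o(1)}$ for congruence covers. The last theorem shows that this inequality is false for them in general.

\begin{bigthm}\label{thm:C}
Every commensurability class of closed arithmetic hyperbolic 3-manifolds contains a tower of principal congruence manifolds $M_n$, with volumes $V_n\to\infty$, such that
\[
\sqrt{\lambda(M_n)}\le CV_n^{-1/3}\qquad\text{and}\qquad\rho(M_n)\le CV_n^{-1/3}\sqrt{\log V_n},
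\]
where $\lambda(M_n)$ is the first eigenvalue of the Laplacian on coexact 1-forms.
\end{bigthm}

The idea that a Fuglede--Kadison determinant should be computed by counting approximate solutions rather than exact ones comes from entropy theory; see Li--Thom \cite{LT} for amenable groups and Hayes \cite{Hayes} for a single operator over a sofic group. Our argument uses no group action. The Cheeger--M\"uller theorem expresses $V/6\pi$ as a sum of contributions from torsion, the regulator and the small eigenvalues. We show that the last two also count integral cycles. This is possible because real cochains can be rounded to integral ones with bounded error, as in \cite{BS,Zung}. Although the regulator and the small eigenvalues may be exponentially large or small, they involve only $O(V/R)$ dimensions, and this keeps all comparison losses subexponential.

\subsection{Brief Outline}
Section \ref{sec:2} compares geodesics with cellular cycles and differential forms with cochains. Section \ref{sec:3} estimates the analytic torsion up to the contribution of the small eigenvalues. Section \ref{sec:4} counts cycles in the $\ell^2$-norm. Theorems \ref{thm:A} and \ref{thm:B} and their corollaries are proved in Section \ref{sec:5}. Section \ref{sec:6} proves Theorem \ref{thm:C} and depends only on Section \ref{sec:2}.

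\begin{remark}
In Sections \ref{sec:2}--\ref{sec:4}, the letters $c$ and $C$ used as constants are positive, depend only on $\e$, and may change from line to line. The same applies to the constants implied by $O(\cdot)$. We always assume that $R$ is large in terms of $\e$.
\end{remark}

\section{Triangulations and Whitney forms}\label{sec:2}

\subsection{Cycles and geodesics}

By \cite{BDG,Bre} (see also \cite[Section 2]{Rudd}), $M$ has a geodesic triangulation $\cT$ with edges shorter than $\e/4$ whose simplices are uniformly biLipschitz, through their barycentric coordinates, to the standard simplex. It has at most $CV$ simplices, and its stars have bounded size. The cells of the dual celluation $\cT^*$ are uniformly biLipschitz to Euclidean balls, and each dual edge consists of two geodesic segments.

Poincar\'e duality identifies $C^j(\cT)$ with $C_{3-j}(\cT^*)$. We regard 2-cocycles as 1-cycles in $\cT^*$, and 1-cochains as their fillings. Write $|\cdot|_p$ for the $\ell^p$-norm on cochains, so that
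\[
|x|_1\le C\sqrt V\,|x|_2,\qquad |x|_2\le C\sqrt V\,|x|_\infty,\qquad |dx|_2\le C|x|_2 .
\]
For a 2-cocycle $z$ and $\Lambda=\Z$ or $\R$, set
\[
\psi_\Lambda(z)=\min\{|x|_1: x\in C^1(\cT;\Lambda),\ dx=z\},\qquad
\phi_\Lambda(z)=\min\{|x|_2: x\in C^1(\cT;\Lambda),\ dx=z\},
\]
with value $\infty$ if there is no such $x$.

\begin{lem}\label{lem:round}
In the $\ell^2$-norm, every real cochain is within $C\sqrt V$ of an integral cochain, every real coboundary is within $C\sqrt V$ of the coboundary of an integral cochain, and every real 2-cocycle is within $C\sqrt V$ of an integral 2-cocycle.
\end{lem}

\begin{proof}
The first two statements follow by rounding coefficients. A real 2-cocycle is a cycle in the dual graph. If some of its coefficients are not integers, then the corresponding edges contain a circuit, since no vertex meets exactly one of them. Add a multiple of this circuit, stopping as soon as one of its coefficients becomes an integer, and repeat. No coefficient moves past an integer, so each changes by less than $1$.
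\end{proof}

\begin{lem}\label{lem:dict}
\begin{enumerate}
\item A closed geodesic of length at most $L$ is homotopic to an edge loop in $\cT^*$ with at most $C(L+1)$ edges.
\item Every integral 2-cocycle $z$ is the cycle of a single edge loop with at most $|z|_1+CV$ edges.
\item Let $p,p'$ be edge loops with at most $\ell$ edges, where $\ell\ge2$. Let $z,z'$ be their cycles and $\gamma,\gamma'$ their geodesic representatives. Then for $\Lambda=\Z$ or $\R$,
\[
\delta_\Lambda(\gamma,\gamma')\le C\bigl(\psi_\Lambda(z-z')+\ell\bigr),\qquad
\psi_\Lambda(z-z')\le C\bigl(\delta_\Lambda(\gamma,\gamma')+\ell\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut the geodesic into arcs of length at most $\e/4$ and move their endpoints to nearby vertices. For (2), take each edge with the multiplicity and orientation given by $z$, and add every edge of a spanning tree once in each direction. The resulting directed graph is connected and balanced, so it has an Euler circuit.

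For (3), we may assume that both loops have at least two edges, by adding a backtrack. Let $x$ be an optimal filling of $z-z'$. If $\Lambda=\R$ we may take $x$ rational, since this is a linear program. Choose $m\ge1$ with $mx$ integral, and take $m=1$ if $\Lambda=\Z$. Take $|mx|_1$ oriented polygons according to the coefficients of $mx$, together with collar annuli for $p^m$ and $p'^{-m}$. Each edge of $\cT^*$ occurs equally often with its two orientations among the sides of the polygons and the inner boundaries of the annuli. Gluing these sides in pairs gives an oriented surface with boundary $p^m\sqcup p'^{-m}$. Its $\chi_-$ is at most the number of glued edges, which is at most $Cm(|x|_1+\ell)$. Discard the closed components, and if two components remain, join them by a tube. This proves the first inequality.

Conversely, let $\partial\Sigma$ cover $\gamma$ and $\gamma'^{-1}$ with degree $m$, where $\Sigma$ has no closed components. Homotope the boundary components to powers of $p$ and $p'^{-1}$, so that $\partial\Sigma$ consists of at most $4m\ell$ geodesic segments. Triangulate $\Sigma$ with no vertices other than the endpoints of these segments. There are at most $4m\ell+2\chi_-(\Sigma)$ triangles, and after straightening each has area at most $\pi$. By the Federer--Fleming deformation theorem \cite[Section 10.3]{ECH}, this Lipschitz chain can be pushed to an integral cellular chain with boundary $m(z-z')$ and $\ell^1$-norm at most $C(m\ell+\chi_-(\Sigma))$. The constant is uniform because the cells have bounded geometry. Dividing by $m$ proves the second inequality.
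\end{proof}

\subsection{Whitney forms}

Let $I$ be the de Rham map, which integrates forms over simplices, and let $W$ be the Whitney map \cite{Dod}. Both are chain maps, $IW$ is the identity, and $\|Wx\|\le C|x|_2$, where $\|\cdot\|$ is the $L^2$-norm. In degree one, $Wx=\sum_{v,w}x(v,w)\,b_v\,db_w$, where the $b_v$ are the barycentric coordinates.

Let $B_v$ be the ball of radius $\e/2$ about the vertex $v$; it contains the star of $v$. Put
\[
\|\omega\|_*^2=\sum_v\sup_{B_v}|\omega|^2 .
\]
Then $|I\omega|_2\le C\|\omega\|_*$. Interior elliptic estimates give $\|\omega\|_*\le C(\|\omega\|+\|\Delta\omega\|)$. Therefore
\begin{equation}\label{eq:star}
\|\omega\|_*\le C\|\omega\|\qquad\text{if $\omega$ is a sum of eigenforms with eigenvalues at most }1 .
\end{equation}
For a real cohomology class $a$, let $\|a\|$ be the norm of its harmonic representative. Applying $W$ to cocycles and $I$ to harmonic forms, we get
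\begin{equation}\label{eq:harm}
C^{-1}\|a\|\le\min\{|x|_2: x\text{ is a real cocycle representing }a\}\le C\|a\| .
\end{equation}

Let $\mu_1\le\mu_2\le\cdots$ be the square roots of the eigenvalues of the Laplacian on coexact 1-forms. Let $\sigma_1\le\sigma_2\le\cdots$ be the positive singular values of $d:C^1(\cT;\R)\to C^2(\cT;\R)$. The next comparison is in the spirit of \cite{GS}. We include a proof because we need constants that do not depend on the volume.

\begin{prop}\label{prop:compare}
There is $c_0=c_0(\e)>0$ such that if $\mu_i\le c_0$ or $\sigma_i\le c_0$, then $C^{-1}\sigma_i\le\mu_i\le C\sigma_i$.
\end{prop}

\begin{proof}
It suffices to show that $\mu_i\le C\sigma_i$ when $\sigma_i$ is small, and that $\sigma_i\le C\mu_i$ when $\mu_i$ is small.

Let $x$ lie in the span of the first $i$ singular vectors, and let $\omega$ be the coexact part of $Wx$. Then $d^*\omega=0$, and $d\omega=Wdx$ is bounded. By the interior $W^{1,4}$ estimate for $d+d^*$, the form $\omega$ is continuous and $\|\omega\|_*\le C(\|\omega\|+|dx|_2)$. The form $Wx-\omega$ is closed and is continuous on each simplex, so $x-I\omega$ is a cocycle. As $x$ is orthogonal to the cocycles,
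\[
|x|_2\le|I\omega|_2\le C\|\omega\|+C\sigma_i|x|_2 .
\]
If $\sigma_i$ is small, it follows that $x\mapsto\omega$ is injective and that $\|d\omega\|\le C\sigma_i\|\omega\|$. The min-max principle gives $\mu_i\le C\sigma_i$.

Now let $\omega$ lie in the span of the first $i$ coexact eigenforms. For $y\in B_v$, let $u_v(y)$ be the integral of $\omega$ along the geodesic from $v$ to $y$. Stokes' theorem for geodesic triangles shows that, on a simplex containing $v$ and $w$, both $\omega-du_v$ and $u_v-u_w-I\omega(v,w)$ are bounded by $C\sup_{B_v}|d\omega|$. Put $u=\sum b_vu_v$. Since $\sum b_v=1$,
\[
\omega-du=\sum_vb_v(\omega-du_v)+\sum_{v,w}b_v(u_v-u_w)\,db_w .
\]
Hence, by \eqref{eq:star},
\[
\|\omega-du-WI\omega\|\le C\|d\omega\|_*\le C\mu_i\|\omega\| .
\]
Since $\omega$ is orthogonal to closed forms, every cocycle $x_0$ satisfies $\|\omega\|\le C|I\omega-x_0|_2+C\mu_i\|\omega\|$. On the other hand, $|dI\omega|_2\le C\|d\omega\|_*\le C\mu_i\|\omega\|$. If $\mu_i$ is small, the min-max principle on the space of cochains modulo cocycles gives $\sigma_i\le C\mu_i$.
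\end{proof}

\section{Analytic torsion}\label{sec:3}

From now until the end of Section \ref{sec:5}, the manifold $M$ is $R$-almost thick. Write
\[
\tor=|H_1(M;\Z)_{\rm tors}|,\qquad b=b_1(M),\qquad k=\#\{i:\mu_i\le1/R\},\qquad S=\sum_{i\le k}\log\frac1{\mu_i}.
\]
Let $\Reg$ be the covolume of $H^1(M;\Z)$ in the harmonic norm, with $\Reg=1$ if $b=0$. We use the Cheeger--M\"uller theorem \cite{Che,Mul} in the form found in \cite{BSV,BD}:
\begin{equation}\label{eq:CM}
\tau(M):=\tfrac12\bigl(\log{\det}'\Delta_1-3\log{\det}'\Delta_0\bigr)=\log\tor+2\log\Reg-\log V .
\end{equation}

On $\HH^3$, the Plancherel density for coexact 1-forms of eigenvalue $\mu^2$ is $(1+\mu^2)/\pi^2$. For functions and exact 1-forms of eigenvalue $1+r^2$ it is $r^2/2\pi^2$. Here $\mu,r>0$. So the pointwise heat traces in degrees $0$ and $1$ are
\[
\theta_0(t)=\frac{e^{-t}}{(4\pi t)^{3/2}},\qquad\theta_1(t)=\theta_0(t)+\frac{2+4t}{(4\pi t)^{3/2}} .
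\]

\begin{lem}\label{lem:heat}
If the injectivity radius at $y\in M$ is at least $r\ge\e$, then for $j=0,1$ and all $t>0$,
\[
|\tr e^{-t\Delta_j}(y,y)-\theta_j(t)|\le Ce^{-cr^2/t}.
\]
\end{lem}

\begin{proof}
We use the method of \cite{CGT}. Write $e^{-t\Delta}=\int G_t(s)\cos(s\sqrt\Delta)\,ds$, where $G_t(s)=(4\pi t)^{-1/2}e^{-s^2/4t}$. By finite propagation speed, for $|s|\le r/2$ the wave operators of $M$ and $\HH^3$ agree on forms supported in the $\e/4$-ball about $y$. Let $D$ be the difference of the two heat operators, restricted to this ball. Then $\Delta^mD\Delta^{m'}$ has $L^2$ operator norm at most
\[
2\int_{|s|>r/2}|\partial_s^{2m+2m'}G_t(s)|\,ds\le C_{m,m'}e^{-cr^2/t}.
\]
Elliptic estimates in both variables turn this into a pointwise bound for the kernel of $D$.
\end{proof}

\begin{lem}\label{lem:few}
We have $b+k\le CV/R$. Moreover, for every $0<\delta\le1$, the function Laplacian has at most $C\delta V$ eigenvalues in $(0,\delta^2]$.
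\end{lem}

\begin{proof}
Let $f(\mu)=\bigl(\sin(R\mu/8)/(R\mu/8)\bigr)^4$. Its Fourier transform is supported in $[-R/2,R/2]$. So outside $M_{<R}$ the pointwise trace of $f(\sqrt{\Delta_1})$ equals its value on $\HH^3$, which is at most $C/R$. Also $f(\mu)\le C(1+\mu^2)^{-2}$, so the pointwise trace is at most $C$ everywhere, by Lemma \ref{lem:heat}. Thus $\Tr f(\sqrt{\Delta_1})\le CV/R$. Since $f\ge0$, and $f\ge1/2$ on $[0,1/R]$, the first claim follows.

Let $u$ be a real combination of eigenfunctions with eigenvalues in $(0,\delta^2]$. It vanishes somewhere. Integrating $d(u^2)$ along minimizing geodesics from a zero and using \eqref{eq:star}, we get
\[
\sup u^2\le C\|u\|_*\|du\|_*\le C\delta\|u\|^2 .
\]
So an orthonormal basis $u_j$ of this space satisfies $\sum u_j^2\le C\delta$ pointwise. Integrate over $M$.
\end{proof}

\begin{prop}\label{prop:analytic}
We have
\[
\log\tor+2\log\Reg+S=\frac V{6\pi}+O\Bigl(\frac{V\log R}R\Bigr).
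\]
\end{prop}

\begin{proof}
Put $\Theta(t)=\Tr e^{-t\Delta_1}-3\Tr e^{-t\Delta_0}$ and $\theta=\theta_1-3\theta_0$. The regularized integral of $-\theta(t)\,dt/2t$ over $(0,\infty)$ equals $(4\pi)^{-3/2}\Gamma(-3/2)=1/6\pi$. Splitting the Mellin transforms at a time $T\ge1$ therefore gives
\[
\tau(M)-\frac V{6\pi}=-\frac12\int_0^T(\Theta-V\theta)\frac{dt}t+\frac{b-3}2(\log T+\gamma_0)+\frac V2\int_T^\infty\theta\,\frac{dt}t-\frac12\int_T^\infty(\Theta-b+3)\frac{dt}t,
\]
where $\gamma_0$ is Euler's constant. Take $T=R^2/(C_1\log R)$, with $C_1=C_1(\e)$ large.

By Lemma \ref{lem:heat}, the set $M_{<R}$ contributes $O(V\log T/R)$ to the first term, and its complement contributes $O(Ve^{-cR^2/T})=O(V/R)$. The second term is $O(V\log R/R)$ by Lemma \ref{lem:few}; here we use $V\ge R$, which holds because $M$ contains an embedded $R$-ball. The third term is $O(V/\sqrt T)$.

For the last term, let $\nu_j^2$ be the positive eigenvalues on functions. Then
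\[
\Theta(t)-b+3=\sum_ie^{-t\mu_i^2}-2\sum_je^{-t\nu_j^2}.
\]
For all $\mu>0$,
\[
\frac12\int_T^\infty e^{-t\mu^2}\frac{dt}t=\log_+\frac1{\sqrt T\mu}+O(e^{-T\mu^2}).
\]
Lemma \ref{lem:heat} gives $\Tr e^{-T\Delta_j}=O(V/\sqrt T)$ for $j=0,1$. This bounds the sum of the error terms, and also the number of $\mu_i\le1/\sqrt T$. By Lemma \ref{lem:few}, $\sum_j\log_+(1/\sqrt T\nu_j)=O(V/\sqrt T)$. Finally,
\[
\sum_i\log_+\frac1{\sqrt T\mu_i}=S-k\log\sqrt T+O\Bigl(\frac V{\sqrt T}\log\frac R{\sqrt T}\Bigr)=S+O\Bigl(\frac{V\log R}R\Bigr).
\]
So $\tau(M)+S=V/6\pi+O(V\log R/R)$. Now apply \eqref{eq:CM}, noting that $\log V\le V\log R/R$ because $V\ge R$.
\end{proof}

\section{Counting cycles}\label{sec:4}

In this section we show that each term on the left side of Proposition \ref{prop:analytic} counts integral cycles. We first need to bound the number of short vectors in $H^1(M;\Z)$. The following lemma is an application of Gaussian summation in the style of \cite{Ban}.

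\begin{lem}\label{lem:lattice}
Let $\mathcal L\subset\R^b$ be a lattice, with $b\ge1$, whose dual $\mathcal L^*$ has covering radius at most $r_0$. Then $\mathcal L$ has at most $\bigl(C(1+rr_0/b)\bigr)^b$ points of norm at most $r$.
\end{lem}

\begin{proof}
Put $\vartheta(s)=\sum_{x\in\mathcal L}e^{-\pi|x|^2/s^2}$. By Poisson summation,
\[
s^{-b}\vartheta(s)=\operatorname{covol}(\mathcal L^*)\sum_{y\in\mathcal L^*}e^{-\pi s^2|y|^2},
\]
which decreases in $s$. If $x$ is in the Voronoi cell of $y\in\mathcal L^*$, then $|y|^2\ge|x|^2/2-r_0^2$. So for $s_0=\sqrt b/r_0$,
\[
\vartheta(s_0)\le s_0^b\,e^{\pi b}\int_{\R^b}e^{-\pi s_0^2|x|^2/2}\,dx=(\sqrt2\,e^\pi)^b .
\]
With $s=\max\{s_0,r/\sqrt b\}$, the number of points in question is at most $e^{\pi b}\vartheta(s)\le e^{\pi b}(s/s_0)^b\vartheta(s_0)$.
\end{proof}

Let $\cZ(A)$ be the set of integral 2-cocycles with $|z|_2\le A\sqrt V$, and let $H(A)$ be the number of real cohomology classes they represent. Let $P_\Lambda(A,B)$ be the largest size of a subset of $\cZ(A)$ in which $\phi_\Lambda(z-z')>B\sqrt V$ for all $z\ne z'$.

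\begin{prop}\label{prop:count}
There are $A_0,B_0\ge1$, depending only on $\e$, such that the following holds. If $A\ge A_0$ and $B\ge B_0AR$, then with $\mathcal E=V(\log B)/R$,
\begin{align*}
\log H(A)&=\log\Reg+O(\mathcal E),\\
\log P_\R(A,B)&=\log\Reg+S+O(\mathcal E),\\
\log P_\Z(A,B)&=\log\tor+2\log\Reg+S+O(\mathcal E).
\end{align*}
\end{prop}

\begin{proof}
Let $v(r)$ be the volume of the Euclidean $r$-ball in dimension $b$, so that $v(r)=(r/\sqrt b)^be^{O(b)}$. If $b=0$, all factors involving $b$ below are to be read as $1$. Since $b\le CV/R$ and $B\ge R$, we have $b\log(CBV/b)=O(\mathcal E)$. In particular,
\begin{equation}\label{eq:ball}
\log v(r)=O(\mathcal E)\qquad\text{whenever}\qquad c\sqrt V\le r\le CB\sqrt V .
\end{equation}

\smallskip
\emph{Step 1: the cohomology classes.}
By Poincar\'e duality, the image $\mathcal L_2$ of $H^2(M;\Z)$ in $H^2(M;\R)$ is the lattice dual to $H^1(M;\Z)$, so it has covolume $1/\Reg$. Each of its points is the image of exactly $\tor$ integral classes. By Lemma \ref{lem:round} and \eqref{eq:harm}, its covering radius is at most some $r_0=C\sqrt V$.

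Call a point of $\mathcal L_2$ \emph{short} if its norm is at most $2r_0$. The Voronoi cells of the short points cover the $r_0$-ball, so there are at least $\Reg\cdot v(r_0)$ short points. By \eqref{eq:harm} and Lemma \ref{lem:round}, every integral class lying over a short point has a representative in $\cZ(A_1)$, for some $A_1=A_1(\e)$. In the other direction, the classes of elements of $\cZ(A)$ have norm at most $CA\sqrt V$. Their Voronoi cells lie in a ball of comparable radius, so there are at most $\Reg\cdot v(CA\sqrt V)$ of them.

By \eqref{eq:ball}, for $A_1\le A\le B$ the set $\cZ(A)$ meets $\Reg\cdot e^{O(\mathcal E)}$ real classes and $\tor\cdot\Reg\cdot e^{O(\mathcal E)}$ integral classes. This proves the first formula. Cocycles in different classes over $\Lambda$ are at infinite $\phi_\Lambda$-distance, so it remains to count inside one class.

\smallskip
\emph{Step 2: coordinates inside a class.}
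By Proposition \ref{prop:compare}, we have $\sigma_i\le1$ and $C^{-1}\le\sigma_i/\mu_i\le C$ for $i\le k$, and $\sigma_i\ge c/R$ for $i>k$. Hence
\begin{equation}\label{eq:prod}
\prod_{i\le k}\sigma_i^{-1}=e^{S+O(k)},\qquad k\log B=O(\mathcal E).
\end{equation}
Let $U$ be the span of the first $k$ singular vectors. Decompose a real 1-cochain orthogonally as $x=x'+x''+x_0$, where $x'\in U$, the cochain $x''$ lies in the span of the other singular vectors, and $x_0$ is a cocycle. Then
\begin{equation}\label{eq:realfill}
\phi_\R(dx)=|x'+x''|_2,\qquad|x''|_2\le CR\,|dx|_2 .
\end{equation}
Let $\mathbb T=H^1(M;\R)/H^1(M;\Z)$ with the harmonic metric. It has volume $\Reg$. Write $\|x_0\|_{\mathbb T}$ for the distance from the origin to the image of $x_0$ in $\mathbb T$. If $x$ is integral, then $\phi_\Z(dx)$ is the distance from $x$ to the integral cocycles, and
\begin{equation}\label{eq:intfill}
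\max\{|x'|_2,\ c\|x_0\|_{\mathbb T}\}\le\phi_\Z(dx)\le|x'|_2+|x''|_2+C\|x_0\|_{\mathbb T}+C\sqrt V .
\end{equation}
The left inequality follows from orthogonality and \eqref{eq:harm}. For the right one, \eqref{eq:harm} gives an integral cocycle and a real coboundary whose sum is within $C\|x_0\|_{\mathbb T}$ of $x_0$, and we round the coboundary using Lemma \ref{lem:round}.

Finally, let $\Omega(a)=\{x'\in U:|dx'|_2\le a\sqrt V\}$. This is an ellipsoid with semi-axes $a\sqrt V/\sigma_i$ for $i\le k$.

\smallskip
\emph{Step 3: upper bounds.}
Fix $z_0\in\cZ(A)$. Any element of $\cZ(A)$ in the same class over $\Lambda$ can be written as $z_0+dx$, where $x\in C^1(\cT;\Lambda)$ and $x'\in\Omega(2A)$. Put $r=c_1B\sqrt V$, with $c_1=c_1(\e)$ small, and then take $B_0$ large. By \eqref{eq:realfill}, two such elements whose coordinates $x'$ are within $r$ of each other have $\phi_\R$-distance at most $B\sqrt V$. By \eqref{eq:intfill}, they have $\phi_\Z$-distance at most $B\sqrt V$ if in addition their coordinates in $\mathbb T$ are within $r$. So it suffices to bound the number of balls of radius $r/2$ needed to cover $\Omega(2A)$ and $\mathbb T$.

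The $r$-neighborhood of an ellipsoid with semi-axes $a_i$ lies in the ellipsoid with semi-axes $2(a_i+r)$. Comparing volumes, $\Omega(2A)$ is covered by at most
\[
\prod_{i\le k}C\Bigl(1+\frac{2A\sqrt V}{\sigma_ir}\Bigr)\le\prod_{i\le k}\frac C{\sigma_i}=e^{S+O(\mathcal E)}
\]
balls. By Lemma \ref{lem:lattice}, $H^1(M;\Z)$ has at most $(CBV/b)^b=e^{O(\mathcal E)}$ points of norm at most $r$. So every ball of radius $r/4$ in $\mathbb T$ has volume at least $v(r/4)e^{-O(\mathcal E)}$. By \eqref{eq:ball}, $\mathbb T$ is covered by $\Reg\cdot e^{O(\mathcal E)}$ balls of radius $r/2$.

Thus a separated set has at most $e^{S+O(\mathcal E)}$ elements in each real class when $\Lambda=\R$, and at most $\Reg\cdot e^{S+O(\mathcal E)}$ elements in each integral class when $\Lambda=\Z$. Together with Step 1, this gives both upper bounds.

\smallskip
\emph{Step 4: lower bounds.}
Fix $z_0\in\cZ(A_1)$, and put $r=C_1B\sqrt V$ with $C_1=C_1(\e)$ large. Choose maximal $r$-separated sets $X\subset\Omega(1)$ and $Y\subset\mathbb T$. The $r$-balls about their points cover, so by \eqref{eq:prod} and \eqref{eq:ball},
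\[
|X|\ge\prod_{i\le k}\frac1{C_1B\sigma_i}=e^{S+O(\mathcal E)},\qquad|Y|\ge\frac{\Reg}{v(r)}=\Reg\cdot e^{O(\mathcal E)} .
\]
For $(\xi,y)\in X\times Y$, choose a real cocycle $\tilde y$ representing $y$, and round $\xi+\tilde y$ to an integral cochain $x$. The cochain $\xi+\tilde y$ may be enormous, but its coboundary is small, and so
\[
|dx|_2\le|d\xi|_2+C\sqrt V\le C\sqrt V .
\]
Hence $z_0+dx\in\cZ(A_0)$, for a suitable $A_0=A_0(\e)\ge A_1$. Rounding moves the coordinates in $U$ and in $\mathbb T$ by at most $C\sqrt V$. By \eqref{eq:intfill}, distinct pairs $(\xi,y)$ give cocycles at $\phi_\Z$-distance more than $B\sqrt V$. By \eqref{eq:realfill}, distinct $\xi$ give cocycles at $\phi_\R$-distance more than $B\sqrt V$. Do this for one $z_0$ in each integral class meeting $\cZ(A_1)$, or in each real class, respectively. Together with Step 1, this gives both lower bounds.
\end{proof}

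\section{The torsion growth formula}\label{sec:5}

Length and stable commutator length are $\ell^1$ quantities, while Proposition \ref{prop:count} concerns $\ell^2$-norms. For a single cochain these norms can differ by a power of the volume. For counting problems the difference is negligible, by the following standard covering estimate; compare \cite{Sch}.

\begin{lem}\label{lem:sparse}
For $a\ge1$ there is a set $\cS_a$ of integral cochains, with $\log|\cS_a|\le CV\log(aR)/R$, such that every real cochain $x$ with $|x|_1\le aV$ can be written as
\[
x=x^\sharp+x^\flat,\qquad x^\sharp\in\cS_a,\qquad|x^\flat|_2\le a\sqrt{RV}.
\]
\end{lem}

\begin{proof}
On each simplex where $|x|>aR$, let $x^\sharp$ be $x$ rounded toward zero. Elsewhere let $x^\sharp=0$. Then $|x^\flat|_2^2\le|x^\flat|_\infty|x^\flat|_1\le a^2RV$. The cochain $x^\sharp$ has at most $s=\lceil V/R\rceil$ nonzero coefficients and $\ell^1$-norm at most $aV$. So there are at most
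\[
\binom{\lceil CV\rceil}s\,2^s\binom{\lceil aV\rceil+s}s\le(CaR^2)^s
\]
possibilities for it.
\end{proof}

\begin{prop}\label{prop:main}
Under the hypotheses of Theorem \ref{thm:A}, the following hold up to errors $O(V\log g/R)$, with constants depending on $\e$ and $K$:
\begin{align*}
\log h(KV)&=\log\Reg,\\
\log N_\R(KV,gV)&=\log\Reg+S,\\
\log N_\Z(KV,gV)&=\log\tor+2\log\Reg+S .
\end{align*}
\end{prop}

\begin{proof}
We compare the left sides with the quantities in Proposition \ref{prop:count}. The constants $C_1,C_2,C_3$ below are large in terms of $\e$, and then $R_0$ is chosen large in terms of $\e$ and $K$.

\smallskip
\emph{Lower bounds.}
By Lemma \ref{lem:dict}(2), each $z\in\cZ(A_0)$ is the cycle of an edge loop with at most $CV$ edges. Its geodesic representative $\gamma_z$ has length at most $K_0V$, for a constant $K_0=K_0(\e)\ge1$. In particular, $h(KV)\ge H(A_0)$.

Put $a=C_1g$ and $B=3a\sqrt R$. Then $B\ge B_0A_0R$ and $\log B=O(\log g)$. Let $X\subset\cZ(A_0)$ be a set realizing $P_\Lambda(A_0,B)$, and fix $z\in X$. Suppose that $z'\in X$ satisfies $\delta_\Lambda(\gamma_z,\gamma_{z'})\le gV$. By Lemma \ref{lem:dict}(3), $z'-z=dx$ for some $x\in C^1(\cT;\Lambda)$ with $|x|_1\le aV$.

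Decompose $x$ by Lemma \ref{lem:sparse}. The cochain $x^\flat$ again has coefficients in $\Lambda$. If two elements $z',z''$ give the same $x^\sharp$, then
\[
\phi_\Lambda(z'-z'')\le2a\sqrt{RV}<B\sqrt V,
\]
and so $z'=z''$. Therefore each $z$ has at most $|\cS_a|$ such neighbors $z'$, counting itself. Choosing elements greedily, we obtain
\[
N_\Lambda(KV,gV)\ge P_\Lambda(A_0,B)/|\cS_a| .
\]

\smallskip
\emph{Upper bounds.}
Now put $a=C_2K$, $A=2a\sqrt R$ and $B=g/C_3$. Since $g\ge R^2$ and $R\ge R_0$, we have $A\ge A_0$ and $B\ge B_0AR$. Take a family of geodesics realizing $N_\Lambda(KV,gV)$. By Lemma \ref{lem:dict}(1), they are homotopic to edge loops with at most $aV$ edges.

Apply Lemma \ref{lem:sparse} to the cycles $z$ of these loops. A fraction at least $1/|\cS_a|$ of them have the same $z^\sharp$. Subtracting one cycle of this subfamily from all of them gives elements of $\cZ(A)$. If two of the geodesics had $\phi_\Lambda(z-z')\le B\sqrt V$, then $\psi_\Lambda(z-z')\le CBV$, and Lemma \ref{lem:dict}(3) would give
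\[
\delta_\Lambda(\gamma,\gamma')\le C(B+a)V\le gV,
\]
a contradiction. Hence
\[
N_\Lambda(KV,gV)\le|\cS_a|\,P_\Lambda(A,B).
\]
Applying the same argument to geodesics in distinct rational homology classes gives $h(KV)\le|\cS_a|\,H(A)$.

In both halves of the proof, $\log|\cS_a|=O(V\log g/R)$. Proposition \ref{prop:count} now gives the three formulas.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
By Proposition \ref{prop:main}, both $\log N_\Z(KV,gV)$ and
\[
\log\tor+\log h(KV)+\log N_\R(KV,gV)
\]
equal $\log\tor+2\log\Reg+S$ up to $O(V\log g/R)$. By Proposition \ref{prop:analytic}, this is $V/6\pi$ up to an error of the same size.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Fix a large $g$. For large $n$, Theorem \ref{thm:B} applies to $M_n$ with $R=\sqrt g$. Write $N_n=N_\R(KV_n,gV_n)$, and let $\tor_n$ be the order of the torsion subgroup of $H_1(M_n;\Z)$. Since $1\le h(KV_n)\le N_n$,
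\[
\frac{\log N_n}{V_n}-\frac{C\log g}{\sqrt g}\le\frac1{6\pi}-\frac{\log\tor_n}{V_n}\le\frac{2\log N_n}{V_n}+\frac{C\log g}{\sqrt g}.
\]
Let $n\to\infty$ and then $g\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
Take $K=K_0$ and $g=\max\{R^2,2K/\rho(M)\}$. All loops are rationally nullhomologous, so $h(KV)=1$. Any two geodesics of length at most $KV$ satisfy
\[
\delta_\R(\gamma,\gamma')\le\scl(\gamma)+\scl(\gamma')\le2KV/\rho(M)\le gV .
\]
So $N_\R(KV,gV)=1$, and Theorem \ref{thm:B} gives the estimate.
\end{proof}

\section{An example}\label{sec:6}

We now prove Theorem \ref{thm:C}. The small eigenvalues come from dihedral automorphic forms. Such forms exist on compact arithmetic 3-manifolds, and their spectral parameters lie in arithmetic progressions; see Dever \cite{Dev}. Our observation is that the common difference of the progression tends to zero polynomially in a $\fp$-adic tower. We first show that in a regular cover, a small eigenvalue forces a small isoperimetric ratio with only a logarithmic loss.

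\begin{prop}\label{prop:regular}
For each closed oriented hyperbolic 3-manifold $M_0$ there are constants $c,C>0$ such that every finite regular cover $M$ of volume $V\ge2$ with $\mu_1\sqrt{\log V}\le c$ satisfies
\[
\rho(M)\le C\mu_1\sqrt{\log V}.
\]
\end{prop}

\begin{proof}
Lift a triangulation from $M_0$. By Proposition \ref{prop:compare}, $\sigma_1\le C\mu_1$. Let $U\subset C^1(\cT;\R)$ be the singular space of $\sigma_1$, and let $m=\dim U$. The deck group preserves $U$ and permutes the edges freely. So each diagonal entry of the orthogonal projection onto $U$ is at most $Cm/V$. It follows that, with positive probability, a standard Gaussian vector $x\in U$ satisfies
\[
|x|_2\ge c\sqrt m,\qquad|x|_\infty\le C\sqrt{m\log V/V}.
\]
Put $z=dx$. If $d\tilde x=z$, then $\langle\tilde x,x\rangle=|x|_2^2$, since $x$ is orthogonal to the cocycles. Thus $\psi_\R(z)\ge|x|_2^2/|x|_\infty$. Also $|z|_1\le C\sqrt V\sigma_1|x|_2$. Therefore
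\[
\frac{\psi_\R(z)}{|z|_1}\ge\frac c{\mu_1\sqrt{\log V}} .
\]
Approximate $z$ by a rational coboundary and multiply by a large integer. This lets us assume that $z$ is integral and that $|z|_1\ge V$.

By Lemma \ref{lem:dict}(2), $z$ is the cycle of a loop with at most $C|z|_1$ edges. Its geodesic representative $\gamma$ is rationally nullhomologous and has length at most $C|z|_1$. By Lemma \ref{lem:dict}(3), with $p'$ trivial,
\[
\scl(\gamma)\ge c\,\psi_\R(z)-C|z|_1 .
\]
When $\mu_1\sqrt{\log V}$ is small, the first term dominates, and the claim follows.
\end{proof}

A commensurability class of closed arithmetic hyperbolic 3-manifolds is given by a number field $F$ with exactly one complex place $w$, together with a quaternion division algebra $D$ over $F$ that ramifies at all real places. Fix a maximal order $\mathcal O\subset D$, and let $\Gamma(\fn)$ be the image in $\mathrm{PSL}_2(\C)$ of the principal congruence subgroup of level $\fn$ in $\mathcal O^1$. Choose a quadratic extension $E/F$ in which no ramified place of $D$ splits. Let $\eta$ be its quadratic character, and write $x\mapsto\bar x$ for its conjugation. By Dirichlet's theorem, the units of $E$ with relative norm one form a group of rank one.

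We use two standard facts. The first is automorphic induction followed by the Jacquet--Langlands correspondence \cite{JL}. Suppose that $\chi$ is a unitary Hecke character of $E$ such that:
\begin{enumerate}
\item $\chi$ restricts to $\eta$ on $\A_F^\times$;
\item $\chi_v(z)=z/|z|$ at every real place $v$ of $F$;
\item $\chi_v$ is not conjugation invariant at any finite ramified place $v$ of $D$;
\item $\chi_w=(\alpha_r,\alpha_r^{-1})$, where $\alpha_r(z)=(z/|z|)|z|^{ir}$ and $r$ is real.
\end{enumerate}
Then $\chi$ gives an automorphic representation $\pi$ of $D^\times(\A_F)$ with trivial central character. It is trivial at the real places, and $\pi_w$ is the principal series induced from $(\alpha_r,\alpha_r^{-1})$. The second fact is that if $r\ne0$ and this principal series occurs in $L^2(\Gamma\backslash\mathrm{PSL}_2(\C))$, then $r^2$ is a coexact 1-form eigenvalue of $\Gamma\backslash\HH^3$; see \cite{LL}.

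\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $T$ be the torus over $F$ with $T(F)=E^\times/F^\times$, so that $X=T(\A_F)/T(F)$ is compact. At $w$ we have $T(F_w)=\C^\times=S^1\times\R_{>0}$. Let $J$ be the product of this circle with the compact groups $T(F_v)$ at the ramified places of $D$. Then $J$ embeds in $X$, so every character of $J$ extends to $X$. Start with any unitary extension of $\eta$ to a Hecke character of $E$, and twist it by such a character. This produces $\chi_0$ satisfying (1)--(4) with some parameter $r_0$.

Let $\fp$ be a prime of $F$ of degree one over an odd prime $p$, unramified over $\Q$ and in $E$, at which $D$ and $\chi_0$ are unramified. Let $U_n$ be the product of the following subgroups of $T(\A_F)$: the image of $1+\fp^n\mathcal O_{E,\fp}$, and the images of the local unit groups of $E$ at all other finite places where $D$ is unramified. Consider the homomorphism
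\[
\R_{>0}\longrightarrow X/JU_n .
\]

We claim that its kernel is $e^{\ell_n\Z}$, where $cp^n\le\ell_n<\infty$. An element $s$ of the kernel comes from some $x\in T(F)$ that lies in $JU_n$ away from $w$. Then $y=x/\bar x$ is a unit of relative norm one with $y\equiv1\pmod{\fp^n}$, and $s$ is its absolute value at a fixed place over $w$. Write $y=\zeta y_0^m$, where $\zeta$ is a root of unity and $y_0$ is a fixed generator of these units modulo torsion. Choose $e\ge1$ such that $\zeta^e=1$ for all roots of unity in $E$ and $y_0^e\equiv1\pmod\fp$. For $m\ne0$, at a prime over $\fp$,
\[
n\le\operatorname{ord}(y_0^{em}-1)=\operatorname{ord}(y_0^e-1)+\operatorname{ord}_p(m).
\]
So $|m|\ge cp^n$. The absolute value of $y_0$ over $w$ is not $1$, since otherwise $y_0$ would be a root of unity. This gives the lower bound on $\ell_n$. Taking $x$ to be a suitable power of $y_0$ shows that the kernel is nontrivial, which proves the claim.

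The image of $\R_{>0}$ is therefore a circle. So each character $s\mapsto s^{2\pi ij/\ell_n}$, with $j\in\Z$, extends to $X/JU_n$. Twisting $\chi_0$ by one of these, we obtain $\chi_n$ satisfying (1)--(4) with
\[
0<r_n\le2\pi/\ell_n\le Cp^{-n}.
\]

Let $\pi_n$ be the corresponding representation. Away from $\fp$, the restriction of $\chi_n$ to the local units does not depend on $n$, so the level of $\pi_n$ there is bounded. At $\fp$, its conductor divides $\fp^{2n}$. A suitable translate of the new vector is then fixed by the principal congruence subgroup of level $\fp^n$.

Hence $\pi_n$ contains a nonzero form fixed by the principal congruence subgroup of level $\fn_0\fp^n$ in $\widehat{\mathcal O}^\times$, with $\fn_0$ independent of $n$. This subgroup is normal in $\widehat{\mathcal O}^\times$, and the set $D^\times\backslash D^\times(\A_F)/D_\infty^\times\widehat{\mathcal O}^\times$ is finite. So, after a translation by $\widehat{\mathcal O}^\times$, the form is nonzero on $D_\infty^\times q$, for some finite adele $q$ in a fixed finite set. Its restriction there is a function on $\mathrm{PSL}_2(\C)$ invariant under $\Gamma(\fn\fp^n)$, with $\fn$ independent of $n$. We may enlarge $\fn$ so that $\Gamma(\fn)$ is torsion-free.

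Thus $r_n^2$ is a coexact eigenvalue of $M_n=\Gamma(\fn\fp^n)\backslash\HH^3$. The manifold $M_n$ is a regular cover of $\Gamma(\fn)\backslash\HH^3$ of degree at most $Cp^{3n}$. Therefore
\[
\sqrt{\lambda(M_n)}\le r_n\le CV_n^{-1/3}.
\]
For large $n$, Proposition \ref{prop:regular} gives the bound on $\rho(M_n)$. Discarding the first few terms of the tower completes the proof.
\end{proof}

\begin{remark}
These examples do not contradict \eqref{eq:BV}. Each of these eigenvalues is only polynomially small by our estimate, and we do not produce enough of them to affect $S$ at the scale of the volume. They show that a proof of \eqref{eq:BV} through isoperimetry has to tolerate some geodesics with polynomially bad ratio, as the criterion in Corollary \ref{cor:1} does. Whether congruence covers satisfy that criterion remains open.
\end{remark}

\end{document}
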